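\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\fd}{\mathrm{fd}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[subsection]
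\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{variant}[theorem]{Variant}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the Classification of Field Theories\\ on Topological Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The cobordism hypothesis of Baez and Dolan \cite{BD}, in the form given to it by Lurie \cite{L}, classifies extended field theories on smooth manifolds. In this article we extend the classification to topological manifolds, a problem left open in \cite[Remark 2.4.30]{L}. In every dimension $n\neq 4$ the same statement holds, with the orthogonal group replaced by the homeomorphism group of $\R^n$, provided that idempotents split on the $3$-morphisms and on the $4$-morphisms of the target. We also show that neither condition can be omitted when $n\geq 5$, and that the statement is false when $n=4$.

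\tableofcontents

\subsection*{Terminology}

We write $\Cat_m$ for the $(\infty,1)$-category of $(\infty,m)$-categories. We regard an $(\infty,m)$-category $\cA$ as enriched in $\Cat_{m-1}$, with mapping objects $\cA(x,y)$ or $\Map(x,y)$, and we use the enriched Yoneda lemma, Kan extensions and coends \cite{GH,Hau,Hin}. The \emph{space} of symmetric monoidal functors from $\cA$ to $\cC$ is denoted by $\Fun^{\otimes}(\cA,\cC)$. As in \cite{L}, $\cC^{\sim}$ is the underlying $\infty$-groupoid of $\cC$ and $\cC^{\fd}$ is its fully dualizable part.

Throughout, $n\geq 1$, and $\Top(n)$ is the group of homeomorphisms of $\R^n$ fixing the origin. Manifolds are topological unless we call them smooth, and they need not be compact.

\subsection*{Disclaimer}

The cobordism hypothesis for smooth framed manifolds asserts that evaluation at a point is an equivalence
\[
\Fun^{\otimes}(\Bord_n^{\fr},\cC)\simeq(\cC^{\fd})^{\sim}
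\tag{$\ast$}
\]
for every symmetric monoidal $(\infty,n)$-category $\cC$ \cite[Theorem 2.4.6 and Remark 2.4.8]{L}. Its proof is outlined in \cite{L} (see also \cite{GP2}), and we quote it without reproving it. It is used only for Theorem \ref{main} and its consequences, Example \ref{unor} and Corollary \ref{aut}. Theorems \ref{excision}, \ref{compare} and \ref{sharp} are independent of $(\ast)$.

\section{Formulation of the Topological Cobordism Hypothesis}

We state our results in \S\ref{statement} and define the bordism categories to which they refer in \S\ref{model}.

\subsection{The Cobordism Hypothesis for Topological Manifolds}\label{statement}

Let $X$ be a CW complex, let $\widetilde X\to X$ be a principal $\Top(n)$-bundle, and let $\xi$ be the associated $\R^n$-bundle. A \emph{$\xi$-structure} on a $k$-manifold $M$ is a map of microbundles $\tau_M\oplus\underline{\R}^{n-k}\to\xi$. Manifolds with $\xi$-structure form a symmetric monoidal $(\infty,n)$-category $\Bord_n^{\Top,X}$. When $X$ is a point we speak of \emph{framings} and write $\Bord_n^{\Top,\fr}$. The group $\Top(n)$ acts on this category by changing the framing, and forgetting smooth structures gives an $\OO(n)$-equivariant functor
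\[
\theta:\Bord_n^{\fr}\to\Bord_n^{\Top,\fr}.
\]

\begin{definition}
Let $I\subseteq\{0,\dots,n-1\}$. An $(\infty,n)$-category $\cC$ is \emph{$I$-complete} if idempotents split on its $k$-morphisms for every $k\in I$. That is, the underlying $(\infty,1)$-category of each $k$-fold iterated mapping category of $\cC$ is idempotent complete.
\end{definition}

This holds, for example, if the $(\infty,1)$-categories in question admit sequential colimits. Every $\cC$ has a universal $I$-completion (Proposition \ref{completion}).

\begin{theorem}[Cobordism Hypothesis, Topological Version]\label{main}
Let $n\neq4$, and let $\cC$ be a symmetric monoidal $(\infty,n)$-category.
\begin{itemize}
\item[$(1)$] Evaluation at a point identifies $\Fun^{\otimes}(\Bord_n^{\Top,\fr},\cC)$ with a union of components $\cC^{\mathrm{top}}\subseteq(\cC^{\fd})^{\sim}$. The action of $\OO(n)$ on $\cC^{\mathrm{top}}$ extends to an action of $\Top(n)$.
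\item[$(2)$] For every $(X,\xi)$ there is a natural equivalence
\[
\Fun^{\otimes}(\Bord_n^{\Top,X},\cC)\simeq\Map_{\Top(n)}(\widetilde X,\cC^{\mathrm{top}}).
\]
\item[$(3)$] If $n\leq3$, or if $n\geq5$ and $\cC$ is $\{3,4\}$-complete, then $\cC^{\mathrm{top}}=(\cC^{\fd})^{\sim}$.
\end{itemize}
\end{theorem}

\begin{example}\label{unor}
Let $n\geq5$, and suppose that $\cC$ has duals and is $\{3,4\}$-complete. Taking $X=B\Top(n)$, we find that field theories on unoriented topological manifolds are classified by the homotopy fixed points $(\cC^{\sim})^{h\Top(n)}$.
\end{example}

We will obtain Theorem \ref{main} by combining two results. The first holds in every dimension, including $n=4$.

\begin{theorem}[Excision]\label{excision}
The canonical functor
\[
\varinjlim_{x\in X}\Bord_n^{\Top,\{x\}}\to\Bord_n^{\Top,X}
\]
is an equivalence. Here the colimit is indexed by the $\infty$-groupoid $X$ and is formed in symmetric monoidal $(\infty,n)$-categories.
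\end{theorem}

\begin{theorem}[Comparison]\label{compare}
If $n\leq3$, then $\theta$ is an equivalence. If $n\geq5$, then
\[
\theta^*:\Fun^{\otimes}(\Bord_n^{\Top,\fr},\cC)\to\Fun^{\otimes}(\Bord_n^{\fr},\cC)
\]
is an inclusion of components for every $\cC$, and is an equivalence if $\cC$ is $\{3,4\}$-complete.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Assertions $(1)$ and $(3)$ follow from Theorem \ref{compare} and $(\ast)$. By Theorem \ref{excision}, the left side of $(2)$ is the space of sections of the bundle over $X$ associated to $\widetilde X$ with fiber $\Fun^{\otimes}(\Bord_n^{\Top,\fr},\cC)$. This is the right side of $(2)$.
\end{proof}

The hypotheses of these theorems cannot be dropped.

\begin{theorem}\label{sharp}
In each of the following cases there is an $I$-complete symmetric monoidal $(\infty,n)$-category $\cC$ and a symmetric monoidal functor $\Bord_n^{\fr}\to\cC$ which does not extend along $\theta$:
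\begin{itemize}
\item[$(a)$] $n=4$ and $I=\{0,1,2,3\}$;
\item[$(b)$] $n\geq5$ and $I=\{3\}$;
\item[$(c)$] $n\geq5$ and $I=\{4\}$.
\end{itemize}
\end{theorem}

In dimension $4$, Theorem \ref{excision} still reduces every tangential structure to the framed case, but we do not classify the framed theories.

\begin{remark}
The case $n\leq3$ and a piecewise linear analogue are stated in \cite[Remark 2.4.30]{L}. That remark also explains that for $n\geq5$ one cannot expect $\Top(n)$ to act on $\cC^{\sim}$ for an arbitrary $\cC$ with duals. Theorem \ref{main} shows that this obstacle disappears once idempotents are split.

The closest earlier result is due to Gomez Lopez and Kupers \cite{GLK}, who determine the classifying space of the topological cobordism category for $n\neq4$. This amounts to the case of invertible, non-extended theories. We take from them the plan of combining excision with smoothing theory. For smooth manifolds, excision is deduced from the cobordism hypothesis in \cite[Remark 2.4.20]{L} and is proved directly, using Morse theory, by Grady and Pavlov \cite{GP1}. Our proof uses no handle decompositions. Novey \cite{Novey} compares the ordinary bordism categories of smooth and formally smooth manifolds. She shows that the comparison functor is an equivalence for $n\geq6$, and is fully faithful but not essentially surjective for $n=5$.
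\end{remark}

\subsection{Topological Bordisms as a Segal Space}\label{model}

We define the bordism category together with all of its iterated mapping categories. In this section $X$ may be any space equipped with an $\R^n$-bundle $\xi$.

Let $0\leq k\leq n$, and let $U\subseteq\R^k$ be open. A \emph{manifold over $U$} is a subset $M\subseteq\R^N\times U\subseteq\R^\infty\times U$ which is a $k$-manifold without boundary and is proper over $U$, together with a $\xi$-structure. For $k<n$, the product $M\times\R$ is then a manifold over $U\times\R$. \emph{Families} are defined in the same way, using subsets of $\Delta^p\times\R^N\times U$ whose projection to $\Delta^p$ is a topological submersion.

A \emph{boundary condition} on $U$ is a manifold $R$ over the complement of a compact subset of $U$. We let $\cM^X(U;R)$ be the simplicial set of families which agree with $R$ outside some compact subset of $U$. Such a family is a trivial bundle relative to the complement of a compact set \cite[Essay II, \S1]{KS}. Therefore
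\begin{equation}\label{moduli}
\cM^X(U;R)\cong\coprod_W\big(\Emb(W)\times\Str(W)\big)/\Homeo(W).
\end{equation}
Here $W$ runs over the relative homeomorphism classes. The three simplicial sets consist of embeddings in $\R^\infty\times U$, of $\xi$-structures, and of homeomorphisms, each standard outside a compact set. If $U$ is contractible, then so is $\Emb(W)$. Indeed, the $U$-coordinate ranges over a contractible space, and a family of maps can be made injective, without being changed where it is prescribed, by using new coordinates of $\R^\infty$.

\begin{definition}
We define an $(n-k)$-fold simplicial space $\cH^X(U;R)$. A $p$-simplex of $\cH^X(U;R)_{m_{k+1},\dots,m_n}$ consists of a family $W$ of manifolds over $U\times\R^{n-k}$ and continuous functions $t^i_0\leq\dots\leq t^i_{m_i}$ on $\Delta^p$, for $k<i\leq n$, subject to two conditions:
\begin{itemize}
\item[$(i)$] For some compact $K\subseteq U$, the family $W$ agrees with $R\times\R^{n-k}$ outside $K\times\R^{n-k}$.
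\item[$(ii)$] For some $\epsilon>0$, the family $W$ is \emph{cylindrical} over each of the regions $|x_i-t^i_j|<\epsilon$, $x_i<t^i_0+\epsilon$ and $x_i>t^i_{m_i}-\epsilon$. That is, it agrees there with $P\times\R^{n-i+1}$ for a family $P$ of manifolds over $U\times\R^{i-1-k}$.
\end{itemize}
The simplicial operators repeat or omit the $t^i_j$, replacing the part of $W$ beyond the new outermost levels by a cylinder.
\end{definition}

By inserting cylinders, we may assume that $t^i_0,\dots,t^i_{m_i}$ are distinct without changing any weak homotopy type. On this locus, passage to a cross-section $P$ is a Kan fibration, since a deformation of $P$ can be damped out across the region where $W$ is cylindrical. Moreover, manifolds with a common cross-section glue uniquely. Hence $\cH^X(U;R)$ is an $(n-k)$-fold Segal space, and we use the same symbol for the associated $(\infty,n-k)$-category. Its objects are the points of $\cM^X(U;R)$, and its mapping categories can be computed as strict fibers:
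\begin{equation}\label{homs}
\cH^X(U;R)(M,M')\simeq\cH^X\big(U\times(a,b);R'\big).
\end{equation}
Here $R'$ is $M\times\R$ near level $a$, is $M'\times\R$ near level $b$, and is $R\times\R$ near the rest of the boundary. Composition is given by stacking.

We set $\Bord_n^{\Top,X}=\cH^X(\R^0;\emptyset)$. Its symmetric monoidal structure is the $\Gamma$-object obtained by labelling the components of $W$ with the elements of a finite set. This construction preserves weak equivalences of spaces over $B\Top(n)$.

\begin{variant}
Using smooth submanifolds and maps of vector bundles, we obtain the smooth bordism category of \cite{L,CS}. The only difference is that our manifolds are cylindrical near the levels $t^i_j$ rather than transverse to them, which is immaterial by the existence and uniqueness of collars. Orthogonal projection onto tangent spaces identifies the tangent microbundle of a smooth submanifold with its tangent bundle. This defines the functor $\theta$.
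\end{variant}

\begin{remark}\label{cutting}
Suppose that $U$ is contractible. Let $W:M\to M'$ be a $1$-morphism whose two ends are separated by a bicollared hypersurface $N$ which is horizontal outside a compact set. By \eqref{moduli} we can deform $W$ until $N$ is a cylindrical cross-section. Thus $W$ is equivalent to a composite $M\to N\to M'$.
\end{remark}

\begin{convention}\label{convex}
We will sometimes move a family by an isotopy $(x,s)\mapsto(x,h_x(s))$ in which each $h_x$ is increasing. Where the family is a product with the $s$-axis, this changes only its $\xi$-structure, through the germs of $h$. These germs lie in a convex set containing the identity, so we can restore the product structure there by means of a cutoff function. We always do so.
\end{convention}

The next lemma is the topological form of \cite[Example 2.3.23]{L}.

\begin{lemma}\label{duals}
If $n-k\geq2$, every $1$-morphism of $\cH^X(U;R)$ has left and right adjoints. Every object of $\Bord_n^{\Top,X}$ has a dual.
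\end{lemma}

\begin{proof}
Regard a $1$-morphism as a manifold $W$ over $U\times\R$ which is cylindrical outside a compact interval $J$, and at first ignore $\xi$-structures. If $\rho:\R^2\to\R$ is smooth and has no critical values near $J$, then $\{(v,x,y):(v,x,\rho(y))\in W\}$ is a manifold over $U\times\R^2$. Taking the band $\rho^{-1}J$ to be a cup or a cap gives $2$-morphisms $\eta:\id\to\overline W\circ W$ and $\varepsilon:W\circ\overline W\to\id$, where $\overline W$ is the reflection of $W$. A zigzag band is isotopic to a straight one, so the two triangle composites are cylinders.

Over its band, $\eta$ is the product of $W|_J$ with an interval. By the covering homotopy property, the structure given on one end and along the sides extends over $\eta$. This equips $\overline W$ with a $\xi$-structure. In the same way we extend over $\varepsilon$, obtaining at the other end a second structure $W'$ on $W$. A cylinder with any $\xi$-structure is equivalent to the trace of a path, so it is invertible. The first triangle composite therefore identifies $W'$ with $W$. Both triangle composites are now invertible, so $\overline W$ is right adjoint to $W$. Left adjoints are symmetric, and the same argument with arcs in place of bands gives duals for points.
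\end{proof}

\section{Proof of the Topological Cobordism Hypothesis}

We now prove Theorems \ref{excision} and \ref{compare}. The argument has four steps.
\begin{itemize}
\item[$(1)$] In \S\ref{exact} we show that, in the presence of adjoints, a pushout of symmetric monoidal $(\infty,n)$-categories can be recognized one level of morphisms at a time.
\item[$(2)$] In \S\ref{cuts} we verify this criterion for an open cover $X=X_1\cup X_2$. The geometric input is transversality for real-valued functions.
\item[$(3)$] In \S\ref{idem} we study functors which are surjective up to retracts.
\item[$(4)$] In \S\ref{smoothing} we show that $\theta$ is such a functor. For $n\geq 5$, a framed manifold $M$ of dimension $3$ or $4$ need not be smooth, but $M\times\R$ always contains a smooth framed cross-section.
\end{itemize}

\subsection{Exact Squares}\label{exact}

Let $\cA$ be an $(\infty,m)$-category, and let $F:\cA\to\Cat_{m-1}$ and $G:\cA^{\mathrm{op}}\to\Cat_{m-1}$ be functors. The coend $\int^aF(a)\times G(a)$ is the colimit of the semisimplicial object
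\[
\BAR_q(F,G)=\coprod_{a_0,\dots,a_q}F(a_0)\times\cA(a_0,a_1)\times\dots\times\cA(a_{q-1},a_q)\times G(a_q).
\]
The $a_i$ may range over any set, or any space, of objects which meets every equivalence class. For ordinary categories, the following notion is due to Guitart \cite{Gui}.

\begin{definition}
Let $m\geq1$. A commutative square $\sigma$ of $(\infty,m)$-categories
\[
\xymatrix{\cA_0\ar[r]^{p_1}\ar[d]_{p_2}&\cA_1\ar[d]^{q_1}\\ \cA_2\ar[r]^{q_2}&\cB}
\]
is \emph{exact} if, for all $x_1\in\cA_1$ and $x_2\in\cA_2$, composition induces an equivalence
\[
\int^{a\in\cA_0}\cA_1(x_1,p_1a)\times\cA_2(p_2a,x_2)\to\cB(q_1x_1,q_2x_2).
\]
\end{definition}

We will usually omit $p_i$ and $q_i$ from the notation. Let $\cP(\cA)$ be the $(\infty,1)$-category of $\Cat_{m-1}$-valued presheaves on $\cA$. It is generated under colimits by tensors of representables. Hence $\sigma$ is exact if and only if the Beck--Chevalley transformation $p_{1!}p_2^*\to q_1^*q_{2!}$ is an equivalence.

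\begin{lemma}\label{colim}
Let $\{\cK_j\to\cK'_j\}$ be a natural transformation of diagrams in $\Cat_m$, with colimit $\cK_\infty\to\cK'_\infty$. Suppose that the square with top row $\cK_j\to\cK'_j$ and bottom row $\cK_l\to\cK'_l$ is exact for every morphism $j\to l$ of the index category. Then it is also exact for $l=\infty$.
\end{lemma}

\begin{proof}
The functor $\cP$ carries colimits to limits along restriction functors. By hypothesis, the restrictions $\cP(\cK'_j)\to\cP(\cK_j)$ have left adjoints which commute with the transition functors. In this situation the left adjoint of the limit functor commutes with the projections \cite[Corollary 4.7.4.18]{HA}.
\end{proof}

The next lemma computes the mapping objects of a coend. It generalizes the description of morphisms in a tensor product over a rigid monoidal category, which is familiar from skein theory (compare \cite{Cooke}).

\begin{lemma}\label{coend}
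Let $m\geq2$, and suppose that every $1$-morphism of $\cA$ has a right adjoint. Put $T=\int^aF(a)\times G(a)$. For all $f\in F(a)$ and $g\in G(b)$, the following square is exact:
\[
\xymatrix@C=3.5em{\cA(a,b)\ar[r]^-{h\mapsto hf}\ar[d]_{h\mapsto gh}&F(b)\ar[d]^{(-,g)}\\ G(a)\ar[r]^-{(f,-)}&T.}
\]
\end{lemma}

\begin{proof}
The object $f$ determines a transformation $\cA(a,-)\to F$. This induces a map $\BAR_\bullet(\cA(a,-),G)\to\BAR_\bullet(F,G)$ whose colimit is $(f,-):G(a)\to T$.

We check the hypothesis of Lemma \ref{colim}. Exact squares are closed under pasting and products, so it suffices to treat one face map and one summand at a time. For a face map other than $d_0$, the square is a product of squares having two parallel identity functors. These are exact by the Yoneda lemma. For $d_0$ there is one further factor,
\[
\xymatrix{\cA(a,c)\times\cA(c,d)\ar[r]\ar[d]&F(c)\times\cA(c,d)\ar[d]\\ \cA(a,d)\ar[r]&F(d).}
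\]
Fix $f'\in F(c)$, $u:c\to d$ and $v:a\to d$, and let $u^R$ be right adjoint to $u$. The Yoneda lemma eliminates the variable in $\cA(c,d)$, and the remaining coend is
\[
\int^{h\in\cA(a,c)}\Map(f',hf)\times\Map(uh,v)\simeq\Map(f',u^Rvf)\simeq\Map(uf',vf).
\]
So this factor is exact as well.

Now apply Lemma \ref{colim} in degree $0$, to the summand indexed by $b$. For $f'\in F(b)$ and $g'\in G(a)$ we obtain
\begin{align*}
T\big((f',g),(f,g')\big)&\simeq\int^{h\in\cA(a,b),\,e\in G(b)}\Map(f',hf)\times\Map(g,e)\times\Map(eh,g')\\
&\simeq\int^{h\in\cA(a,b)}\Map(f',hf)\times\Map(gh,g').\qedhere
\end{align*}
\end{proof}

\begin{notation}
Let $\sigma$ be a square as above, let $a,b\in\cA_0$, and let $f:x_1\to a$ and $g:b\to x_2$ be $1$-morphisms of $\cA_1$ and $\cA_2$. We let $\sigma(f,g)$ denote the square
\[
\xymatrix{\cA_0(a,b)\ar[r]^-{\circ f}\ar[d]_{g\circ}&\cA_1(x_1,b)\ar[d]^{g\circ}\\ \cA_2(a,x_2)\ar[r]^-{\circ f}&\cB(x_1,x_2).}
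\]
We say that $\sigma$ \emph{has factorizations} if, for all $x_1\in\cA_1$ and $x_2\in\cA_2$, every $1$-morphism $x_1\to x_2$ of $\cB$ is equivalent to some $g\circ f$ as above, with $a=b$.
\end{notation}

\begin{proposition}\label{up}
Let $m\geq2$, and suppose that the $1$-morphisms of $\cA_0$ have right adjoints. If $\sigma$ has factorizations and every $\sigma(f,g)$ is exact, then $\sigma$ is exact.
\end{proposition}

\begin{proof}
Take $F=\cA_1(x_1,-)$ and $G=\cA_2(-,x_2)$. The functor $T\to\cB(x_1,x_2)$ is essentially surjective because $\sigma$ has factorizations. It carries the square of Lemma \ref{coend} to $\sigma(f,g)$. Both squares are exact, so it induces an equivalence on mapping objects from $(f',g)$ to $(f,g')$. Every pair of objects of $T$ has this form.
\end{proof}

\begin{proposition}\label{pushout}
Let $\sigma$ be an exact square of symmetric monoidal $(\infty,n)$-categories. Suppose that the objects of $\cA_0$, $\cA_1$ and $\cA_2$ have duals, and that $\otimes:\cA_1\times\cA_2\to\cB$ is essentially surjective. Then $\sigma$ is a pushout square.
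\end{proposition}

\begin{proof}
The pushout is the bar construction $T=\cA_1\otimes_{\cA_0}\cA_2$, which is a coend over the delooping $B\cA_0$. Lemma \ref{coend}, with $f$ and $g$ the unit objects, shows that the pushout square is exact. Hence $T\to\cB$ induces equivalences $T(x_1,x_2)\simeq\cB(x_1,x_2)$. Every object of $T$ or of $\cB$ has the form $x_1\otimes x_2$, and in both categories
\[
\Map(x_1\otimes x_2,\,y_1\otimes y_2)\simeq\Map(x_1\otimes y_1^\vee,\,x_2^\vee\otimes y_2).
\]
Thus $T\to\cB$ is an equivalence.
\end{proof}

\subsection{Excision}\label{cuts}

Let $X=X_1\cup X_2$ be an open cover, and put $X_0=X_1\cap X_2$. To apply Proposition \ref{up} repeatedly, we need a class of squares which is closed under the operation $\sigma\mapsto\sigma(f,g)$.

\begin{definition}
Let $0\leq k<n$, and put
\[
U_1=(0,2)^k,\qquad U_2=(1,3)^k,\qquad U_0=U_1\cap U_2,\qquad U=U_1\cup U_2.
\]
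Let $R$ be a manifold over the complement in $U$ of a compact subset of $U_0$, and suppose that its $\xi$-structure maps the part over $U_i$ into $X_i$ for $i=1,2$. Extension by $R$ gives a strictly commutative square with $\cA_i=\cH^{X_i}(U_i;R)$ and $\cB=\cH^X(U;R)$. We call it a \emph{standard square of level $k$}.
\end{definition}

The standard square of level $0$ consists of the categories $\Bord_n^{\Top,X_i}$ and $\Bord_n^{\Top,X}$.

Fix objects $M_1\in\cA_1$ and $M_2\in\cA_2$, extended by $R$ over $U$, and write $(x,s)$ for a point of $U\times\R$. Given $b,c\in(0,3)$, consider the disjoint closed sets
\[
Z_1=\{s\leq0\}\cup\{x\notin U_1,\ s\leq c\},\qquad Z_2=\{s\geq3\}\cup\{x\notin U_2,\ s\geq b\}.
\]
Their complement is
\[
V_{b,c}=\big(U_1\times(0,b)\big)\cup\big(U_0\times(0,3)\big)\cup\big(U_2\times(c,3)\big).
\]
Let $R'$ be the boundary condition which is $M_i\times\R$ near $Z_i$, and is $R\times\R$ for $x$ outside a compact subset of $U$.

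\begin{lemma}\label{compress}
The inclusion $\cH^X(V_{b,c};R')\to\cH^X(U\times(0,3);R')\simeq\cB(M_1,M_2)$ is a levelwise weak equivalence.
\end{lemma}

\begin{proof}
A compact family in the target agrees with the cylinder on $R$ for $x$ outside a compact set $K\subseteq U$. The compact sets $K-U_2$ and $K-U_1$ are disjoint. Choose a continuous function $\gamma:U\to(0,3)$ which is less than $b$ on the first and greater than $c$ on the second. Extend the family by cylinders over $U\times\R$, and apply the isotopy
\[
(x,s)\mapsto\big(x,\gamma(x)+\lambda(s-\gamma(x))\big),
\]
with $\lambda$ decreasing from $1$ (Convention \ref{convex}). This preserves the condition of agreeing with the cylinder on $M_i$ near $Z_i$. For small $\lambda>0$ the whole family satisfies that condition.
\end{proof}

This proof applies to any two open sets $U_1,U_2$ and to any interval in place of $(0,3)$.

\begin{lemma}\label{next}
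If $\sigma$ is a standard square of level $k\leq n-2$, then each $\sigma(f,g)$ is equivalent to a standard square of level $k+1$.
\end{lemma}

\begin{proof}
Place $f:M_1\to N$ over $0\leq s\leq1$ and $g:N'\to M_2$ over $2\leq s\leq3$, and extend by $R\times\R$. This gives a manifold $R^+$ over the complement in $U\times(0,3)$ of a compact subset of $U_0\times(1,2)$. By \eqref{homs}, the square $\sigma(f,g)$ is given by extension by $R^+$ for the regions
\[
U_0\times(1,2),\qquad U_1\times(0,2),\qquad U_2\times(1,3),\qquad U\times(0,3).
\]
Over the second region $R^+$ maps to $X_1$, and over the third it maps to $X_2$. By Lemma \ref{compress} we may replace the fourth region by $V_{2,1}$, which is the union of the second and third.
\end{proof}

We will use two known results.
\begin{itemize}
\item[$(T)$] \emph{Topological transversality} (\cite[Essay III, \S1]{KS}, completed in all dimensions by Quinn \cite{Q}). Let $u$ be a continuous real-valued function on a manifold. Suppose that, outside a compact set, its zero set is a hypersurface with a given bicollar whose coordinate is $u$. Then an arbitrarily small, compactly supported change of $u$ makes this true everywhere, with a bicollar agreeing with the given one outside a compact set.
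\item[$(F)$] \emph{The flag complex theorem} (Galatius and Randal-Williams \cite[Theorem 6.2]{GRW}). Let $E_0\to\Phi$ be a surjection with a local section through every point, and let $<$ be a relation which is open in $E_0\times_\Phi E_0$. Let $E_q$ be the space of tuples $(v_0,\dots,v_q)$ with $v_i<v_j$ for $i<j$. Suppose that for any $v_1,\dots,v_r$ in one fiber there is a $v$ with $v_i<v$ for all $i$. Then $|E_\bullet|\to\Phi$ is a weak equivalence.
\end{itemize}

\begin{proposition}\label{top}
Every standard square has factorizations. Every standard square of level $n-1$ is exact.
\end{proposition}

\begin{proof}
Fix $M_1$ and $M_2$, and put $V=V_{1,2}$. The part of $V$ with $1<s<2$ is $U_0\times(1,2)$. Outside a compact subset of $V$, the manifold $R'$ maps to $X_1$ where $s<2$ and to $X_2$ where $s>1$.

Let $D_q$ be the simplicial set of tuples $(W;t_0<\dots<t_q)$, where $W\in\cM^X(V;R')$ and $t_j\in(1,2)$, such that:
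\begin{itemize}
\item $W$ is cylindrical near each level $s=t_j$, and the underlying manifold of this cross-section is constant in the family;
\item $W$ maps to $X_1$ where $s\leq t_q$, and to $X_2$ where $s\geq t_0$.
\end{itemize}
We claim that the augmentation $|D_\bullet|\to\cM^X(V;R')$ is a weak equivalence.

The claim implies the proposition. By Lemma \ref{compress}, every $1$-morphism $M_1\to M_2$ is then equivalent to one coming from $D_0$, and this is a factorization. If $k=n-1$, then $\cM^X(V;R')\simeq\cB(M_1,M_2)$, and $D_\bullet$ is a model for the bar construction. Its space of objects is $\coprod_N\Str(N)$, where $N$ runs over the underlying manifolds of objects of $\cA_0$ and the structures map to $X_0$. The pieces of $W$ below $t_0$, between consecutive levels, and above $t_q$ are morphisms of $\cA_1$, $\cA_0$ and $\cA_2$. Requiring the outer pieces to lie over $V$ is harmless, by Lemma \ref{compress} applied to the pairs $(U_1,U_0)$ and $(U_0,U_2)$.

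To prove the claim, fix a summand of \eqref{moduli} and its underlying manifold $W$. Let $\Phi$ be the space of maps $W\to X$ which are standard outside a compact set. A \emph{cut} of $W$ consists of the following data:
\begin{itemize}
\item a manifold $N$ over $U_0$, without $\xi$-structure, which agrees with $R$ outside a compact set, and an interval $[t-\epsilon,t+\epsilon]\subseteq(1,2)$ with $\epsilon>0$;
\item a continuous function $u:W\to\R$ which equals $s-t$ outside a compact set;
\item a homeomorphism $N\times[-\epsilon,\epsilon]\cong u^{-1}[-\epsilon,\epsilon]$ over $[-\epsilon,\epsilon]$, which is $(y,r)\mapsto(y,t+r)$ outside a compact set.
\end{itemize}
We take $N$ to be a discrete variable. The spaces of maps carry the direct limit, over their compact supports, of the compact-open topologies, and we work with compactly generated spaces.

Say that a cut is \emph{admissible} for $\phi\in\Phi$ if $\phi\{u\leq0\}\subseteq X_1$ and $\phi\{u\geq0\}\subseteq X_2$. For two cuts, write $v<v'$ if $t<t'$ and $\{u\leq0\}\subseteq\{u'<0\}$. Both conditions are open, because the required inclusions hold automatically outside a compact set. Let $E_0$ be the space of pairs $(\phi,v)$ with $v$ admissible for $\phi$. Holding $v$ fixed gives local sections of $E_0\to\Phi$.

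Let $v_1,\dots,v_r$ be admissible for $\phi$, where $r\geq0$. The closed sets
\[
A=\phi^{-1}(X-X_2)\cup\bigcup_i\{u_i\leq0\},\qquad A'=\phi^{-1}(X-X_1)
\]
are disjoint. Choose $t\in(1,2)$ larger than every $t_i$. Outside a compact set, $s-t$ is negative on $A$ and positive on $A'$. A partition of unity therefore gives a function $u$ which equals $s-t$ outside a compact set, is negative on $A$, and is positive on $A'$. Apply $(T)$ without changing these signs, and embed the zero set over $U_0$. The result is an admissible cut $v$ with $v_i<v$ for all $i$. By $(F)$, the map $|E_\bullet|\to\Phi$ is a weak equivalence.

Pass to singular complexes. The forgetful map $\Str(W)\to\Phi$ is a Kan fibration, so the pullback $E'_\bullet=E_\bullet\times_\Phi\Str(W)$ has realization equivalent to $\Str(W)$. Let $D'_\bullet$ be the pullback of $D_\bullet$ to $\Emb(W)\times\Str(W)$, with the additional contractible choice of a closed cylindrical slab in $1<s<2$ centered at each level $t_j$. The functions $u_j=s-t_j$, computed with the given embedding, define a semisimplicial map $D'_\bullet\to E'_\bullet$ over $\Str(W)$.

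This map is a levelwise weak equivalence. To see this, replace each cut by the germ of its bicollar along $N$, together with $t$ and the sign of $u$. This does not change the homotopy type of $E'_q$, since bicollars can be shrunk and the functions $u$ with given germ and sign form a convex set. Next, an admissible $\xi$-structure can be made cylindrical near the cuts by collapsing small collars, in families and relative to subfamilies. It remains to choose an embedding with the prescribed germs which carries the successive pieces of $W$ into the regions
\[
V\cap\{s<t_0\},\qquad U_0\times(t_{j-1},t_j),\qquad V\cap\{s>t_q\}.
\]
These regions are contractible, so this is a contractible choice.

Hence $|D'_\bullet|\to\Emb(W)\times\Str(W)$ is a weak equivalence. Dividing by the free action of $\Homeo(W)$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{excision}]
Every standard square is exact, by descending induction on the level. Proposition \ref{top} treats level $n-1$ and supplies factorizations at every level. Lemmas \ref{duals} and \ref{next} then allow us to apply Proposition \ref{up}. At level $0$, every point maps to $X_1$ or to $X_2$, so Proposition \ref{pushout} gives
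\[
\Bord_n^{\Top,X}\simeq\Bord_n^{\Top,X_1}\otimes_{\Bord_n^{\Top,X_0}}\Bord_n^{\Top,X_2}.
\]
The theorem is clear when $X$ is empty or contractible. Attaching one cell at a time, we deduce it for finite complexes. Each family of manifolds has compact image in $X$, so both sides commute with the union over finite subcomplexes.
\end{proof}

\subsection{Splitting Idempotents}\label{idem}

For $I\subseteq\{0,\dots,n-1\}$, put $I^-=\{k-1:k\in I,\ k>0\}$.

\begin{definition}
A map of spaces is \emph{$\emptyset$-dense} if it is an equivalence. For $n>0$, a functor $\cA\to\cB$ of $(\infty,n)$-categories is \emph{$I$-dense} if it induces $I^-$-dense functors on mapping categories, and every object of $\cB$ is a retract of (if $0\in I$) or equivalent to (if $0\notin I$) the image of an object of $\cA$.
\end{definition}

The $\emptyset$-dense functors are the equivalences. Both $I$-dense functors and $I$-complete categories are closed under finite products and under coproducts.

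\begin{proposition}\label{dense}
Let $\cA\to\cB$ be $I$-dense. Then $\Map_{\Cat_n}(\cB,\cC)\to\Map_{\Cat_n}(\cA,\cC)$ is an inclusion of components for every $\cC$, and is an equivalence if $\cC$ is $I$-complete. The same holds for symmetric monoidal categories and functors.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\cA'\subseteq\cB$ be the full subcategory on the essential image.

Choose a set $S$ of objects of $\cA$ meeting every equivalence class. Then $\cA$ is presented by the simplicial object of $\Cat_{n-1}$ given by
\[
\cA_q=\coprod_{s_0,\dots,s_q\in S}\cA(s_0,s_1)\times\dots\times\cA(s_{q-1},s_q).
\]
Define $\cA'_\bullet$ in the same way, and define $\cC^\phi_\bullet$ in the same way for a map $\phi:S\to\cC^\sim$. The fiber of $\Map(\cA,\cC)\to\Map(S,\cC^\sim)$ over $\phi$ is the space of simplicial maps $\cA_\bullet\to\cC^\phi_\bullet$ which are the identity in degree $0$. The space of simplicial maps is a limit of the spaces $\Map(\cA_q,\cC^\phi_r)$. Each $\cA_q\to\cA'_q$ is $I^-$-dense, and each $\cC^\phi_r$ is $I^-$-complete if $\cC$ is $I$-complete. Limits preserve equivalences and inclusions of components. The inductive hypothesis therefore proves the assertion for $\cA\to\cA'$.

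It remains to treat $\cA'\subseteq\cB$ when $0\in I$. Restriction of $\Cat_{n-1}$-valued functors from $\cB\times\cC^{\mathrm{op}}$ to $\cA'\times\cC^{\mathrm{op}}$ has a fully faithful left adjoint. It is conservative because every object of $\cB$ is a retract of an object of $\cA'$. So it is an equivalence. By the Yoneda lemma, functors into $\cC$ correspond to the components on which all values are representable presheaves. If idempotents split on the objects of $\cC$, retracts of representables are representable, and this condition can be tested on $\cA'$.

Finally, a symmetric monoidal category is a functor from finite pointed sets to $\Cat_n$. Hence $\Fun^\otimes(\cA,\cC)$ is a limit of the spaces $\Map(\cA^q,\cC^r)$, and the last assertion follows.
\end{proof}

\begin{proposition}\label{completion}
Every $(\infty,n)$-category $\cA$ admits an $I$-dense functor $\cA\to L_I\cA$ with $I$-complete target. This defines a localization $L_I$ which preserves finite products, and hence symmetric monoidal structures.
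\end{proposition}

\begin{proof}
The second assertion follows from the first and Proposition \ref{dense}. By induction, we can therefore apply $L_{I^-}$ to all the mapping categories of $\cA$. If $0\notin I$, the result is $L_I\cA$. If $0\in I$, we take its closure under retracts in its category of presheaves. The new mapping categories are retracts of $I^-$-complete categories, so they are again local for $L_{I^-}$.
\end{proof}

\subsection{Smoothing up to Retracts}\label{smoothing}

We need the following facts from smoothing theory.
\begin{itemize}
\item[$(S1)$] Let $W$ be a compact $n$-manifold with a smooth structure near its boundary, where $n\neq4$. The space of extensions of this smooth structure is equivalent to the space of extensions of the vector bundle structure on $\tau_W$. For $n\geq5$ see \cite[Essay V]{KS}. For $n\leq3$ both spaces are contractible and $\OO(n)\simeq\Top(n)$; in dimension $3$ this is due to Moise, Cerf and Hatcher \cite{Hat}.
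\item[$(S2)$] Let $5\leq m\leq n$, and let $W$ be a framed $m$-manifold which is smooth, with a smooth framing, near a closed subset. Relative to that subset, $W$ has a smooth structure for which the framing is homotopic to a smooth one. This follows from the classification of smoothings and the stability theorem for $\Top(m)/\OO(m)$ \cite[Essays IV and V]{KS}.
\item[$(S3)$] For $n\geq4$ and $i\leq4$, the group $\pi_i(\Top(n)/\OO(n))$ is $\Z/2$ if $i=3$ and is trivial otherwise (\cite[Essay V]{KS} and \cite[\S8.7]{FQ}).
\end{itemize}

A connected $3$-manifold $M$ has an essentially unique smooth structure. Let $n\geq4$, and suppose that $M$ has a framing which is smooth outside a compact set. By $(S3)$ there is a single obstruction $o(M)\in H^3_c(M;\Z/2)=\Z/2$ to making the framing smooth by a compactly supported homotopy. If $P$ is a compact connected framed $4$-manifold with connected nonempty boundary, then
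\begin{equation}\label{ks}
o(\partial P)=\ks(P).
\end{equation}
Indeed, the Kirby--Siebenmann invariant $\ks(P)$ is the obstruction to extending the vector bundle structure from $\partial P$ over $P$. The framing gives another vector bundle structure which does extend, and $o(\partial P)$ is the difference between the two.

\begin{proposition}\label{thetadense}
The functor $\theta$ is $\emptyset$-dense for $n\leq3$ and is $\{3,4\}$-dense for $n\geq5$.
\end{proposition}

\begin{proof}
By \eqref{homs}, the functor induced by $\theta$ on a $k$-fold iterated mapping category is the forgetful functor from the smooth to the topological version of $\cH^{\fr}(U;R)$. Here $U\subseteq\R^k$ is an open box and $R$ is a smooth collar.

Suppose first that $k=n$. Both sides are spaces over $\coprod_WB\Homeo(W)$. On the topological side, the homotopy fiber is the space of framings of $W$ relative to the boundary. On the smooth side, it is the space of smooth structures together with a smooth framing. By $(S1)$, the latter is the space of vector bundle structures on $\tau_W$ together with a trivialization. So the two fibers are equivalent.

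Now let $k<n$, and let $M$ be a topological object. By \eqref{moduli}, $M$ is equivalent to a smooth object as soon as the manifold and its framing can be smoothed relative to $R$. This is possible for $k\leq2$, because $M$ is smoothable and $\Top(n)/\OO(n)$ is $2$-connected. It is possible for $k\geq5$ by $(S2)$.

In the two remaining cases $n\geq5$. We will find a hypersurface $N\subseteq M\times(0,1)$ as in Remark \ref{cutting} which can be smoothed together with its framing. The identity of $M$ then factors through $N$, so that $M$ is a retract of a smooth object.

Let $k=4$. By $(S2)$, the $5$-manifold $M\times(0,1)$ and its framing can be smoothed relative to $R\times(0,1)$. Approximate the function $s-\frac12$ to within $\frac14$ by a smooth function which has $0$ as a regular value, leaving it unchanged over the complement of a compact subset of $U$. Take $N$ to be the zero set.

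Let $k=3$. We treat the components of $M$ separately. On a component with $o=0$ we use the level $s=\frac12$. For a component with $o=1$, let $\Sigma$ be the Poincar\'e homology sphere and let $\Sigma_0$ be the complement of an open ball in $\Sigma$. By Freedman's theorems \cite{FQ}, $\Sigma$ bounds a compact contractible manifold $Q$, and $\ks(Q)=1$ because $\Sigma$ has Rokhlin invariant $1$. The double $Q\cup_{\Sigma_0}Q$ is contractible with boundary $S^3$, so by Freedman it is a $4$-ball.

Choose a smooth ball $D^3$ in our component. Identify $D^3\times[\frac14,\frac34]$ with $Q\cup_{\Sigma_0}Q$ so that $\partial D^3\times\{\frac12\}$ corresponds to $\partial\Sigma_0$, and put
\[
N=\big((M-D^3)\times\{\tfrac12\}\big)\cup\Sigma_0.
\]
Thus $N$ is obtained from $M$ by replacing one part of $\partial Q=D^3\cup\Sigma_0$ by the other. By \eqref{ks},
\[
o(N)=o(M)+o(\partial Q)=1+\ks(Q)=0.\qedhere
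\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Combine Propositions \ref{thetadense} and \ref{dense}.
\end{proof}

\section{Beyond the Topological Cobordism Hypothesis}

In \S\ref{counter} we prove Theorem \ref{sharp}. In \S\ref{auto} we show that $\Top(n)$ is the full symmetry group of the framed topological bordism category. We abbreviate $\cS=\Bord_n^{\fr}$ and $\cT=\Bord_n^{\Top,\fr}$, and we identify a $k$-morphism with the compact manifold that it determines.

\subsection{Counterexamples}\label{counter}

\begin{lemma}\label{hcob}
Every invertible $k$-morphism $W:M\to N$ of $\cT$, for $1\leq k\leq n$, is an $h$-cobordism. Equivalent $k$-morphisms are homotopy equivalent relative to their boundaries.
\end{lemma}

\begin{proof}
Equivalent $n$-morphisms are homeomorphic relative to their boundaries, and the first assertion for $k+1$ implies the second for $k$. So we may assume the second assertion for $k$ and deduce the first. Let $W'$ be inverse to $W$. Then $M\to W\cup_NW'$ is a homotopy equivalence, and so is the inclusion of the first piece $W\to W\cup_NW'\cup_MW$. The two-out-of-six property shows that $M\to W$ is a homotopy equivalence. The same argument applies to $N$.
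\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We take the functor $\cS\to L_I\cS$, and suppose that it has an extension $r:\cT\to L_I\cS$.

$(a)$ Remove open balls from a $K3$ surface and from a smooth manifold which is homeomorphic but not diffeomorphic to it \cite{FS}. This gives nondiffeomorphic smoothings $P$ and $P'$ of a single manifold, which we may assume to agree near the boundary. The manifold $P$ is spin and is homotopy equivalent to a wedge of $2$-spheres, so it has a smooth framing. Since $H^3(P,\partial P;\Z/2)=0$, fact $(S3)$ shows that this framing is topologically homotopic, relative to the boundary, to a smooth framing of $P'$. We obtain two $4$-morphisms $\emptyset\to S^3$ which are inequivalent in $\cS$ but equivalent in $\cT$. They remain inequivalent in $L_I\cS$, because an $I$-dense functor induces equivalences on spaces of $n$-morphisms. This contradicts the existence of $r$.

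In cases $(b)$ and $(c)$, Theorem \ref{compare} shows that $L_I\theta\circ r$ is equivalent, under $\cS$, to the canonical functor $\cT\to L_I\cT$. For $j=1,2$, let $P_j$ be the complement of an open ball in the connected sum of $j$ copies of Freedman's $E_8$-manifold. It is spin and is homotopy equivalent to a wedge of $2$-spheres, so it has a framing. By \eqref{ks}, $o(\partial P_j)\equiv j\pmod 2$.

$(b)$ We may assume that the framing of $\partial P_2$ is smooth. Since $I=\{3\}$, completion does not change the category of $4$-morphisms $\emptyset\to\partial P_2$ in either $\cS$ or $\cT$. Hence $P_2$ is equivalent in $\cT$ to the smooth manifold $r(P_2)$. By Lemma \ref{hcob}, capping off $r(P_2)$ gives a closed, simply connected, smooth $4$-manifold with intersection form $E_8\oplus E_8$. This contradicts Donaldson's theorem that a definite form of such a manifold is diagonalizable \cite{Don}.

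$(c)$ Regard $M=\partial P_1$ as an object of $\Omega^3\cT$, the category of closed $3$-morphisms. Since $3\notin I$, the object $r(M)$ is equivalent to a closed smooth framed $3$-manifold $N$. Thus $M\simeq N$ in $\Omega^3L_I\cT$. The categorical dimensions of these objects are $M\times S^1$ and $N\times S^1$, with the product framings, so these are equivalent in $\Omega^4L_I\cT$. The functor $\Omega^4\cT\to\Omega^4L_I\cT$ is fully faithful. Lemma \ref{hcob} therefore gives a framed $h$-cobordism $W$ from $M\times S^1$ to $N\times S^1$. In particular $N$ is simply connected, so $N\cong S^3$ by the Poincar\'e conjecture. Form the closed $5$-manifold
\[
Y=(P_1\times S^1)\cup W\cup(D^4\times S^1).
\]
The framing of the first two pieces and the smooth structure of the third make $\tau_Y$ stably a vector bundle. So $Y$ is smoothable \cite[Essay IV]{KS}.

We have $\pi_1Y=\Z$, and the universal cover $\widetilde Y$ is spin and is homotopy equivalent to the $E_8$-manifold. A smooth hypersurface $H\subseteq Y$ dual to a generator of $H^1(Y;\Z)$ lifts to $\widetilde Y$, where it represents a generator of $H_4$. In particular $H$ is spin. By Novikov's theorem \cite{Nov}, its signature equals that of the form $\langle\alpha\cup\beta,[H]\rangle$ on $H^2(\widetilde Y;\R)$, which is $\pm8$. This contradicts Rokhlin's theorem that the signature of a closed smooth spin $4$-manifold is divisible by $16$.
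\end{proof}

\subsection{Automorphisms of the Bordism Category}\label{auto}

It is stated in \cite[Remark 2.4.30]{L} that the automorphism group of $\Bord_n^{\fr}$ is $\mathrm{PL}(n)$ when $n\neq4$. Theorem \ref{main} yields the topological counterpart.

\begin{corollary}\label{aut}
For $n\neq4$, the action map $\Top(n)\to\Aut^\otimes(\Bord_n^{\Top,\fr})$ is an equivalence.
\end{corollary}

\begin{proof}
Since $\cT$ has duals, Theorem \ref{main} shows that evaluation $\Aut^\otimes(\cT)\to\cT^\sim$ is an inclusion of components. It lands among the one-point objects, since these are the indecomposable elements of the monoid $\pi_0\cT^\sim$. So it suffices to show that the orbit map identifies $\Top(n)$ with the space of one-point objects in $\cT^\sim$.

In each term of the $n$-fold Segal space defining $\cT$, take the components which contain a totally degenerate simplex on a one-point object. These consist of subdivided cubes, all of whose cells are disks. The Alexander trick, applied cell by cell, shows that the relevant homeomorphism groups are contractible. The space of framings of such a cube is equivalent to $\Top(n)$. We thus obtain an essentially constant Segal subspace $\mathcal D$ with value $\Top(n)$.

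By Lemma \ref{hcob}, an invertible $k$-morphism of $\cT$ between $(k-1)$-morphisms of $\mathcal D$ is a contractible manifold with boundary $S^{k-1}$. By the topological Poincar\'e conjecture, which is known in all dimensions, it is a disk. So it belongs to $\mathcal D$. Descending induction on $k$ now identifies each mapping space of $\mathcal D$ with the corresponding space of equivalences in $\cT$. Hence $\mathcal D\to\cT^\sim$ is an inclusion of components, whose image consists of the one-point objects.
\end{proof}

\end{document}
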